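# Gårding's theorem for diffeomorphism groups, gauge groups and other nuclear Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous unitary representation of a diffeomorphism group or a gauge group has a dense space of smooth vectors. The theorem holds for every Lie group that has a nuclear Lie algebra and satisfies a form of Kolmogorov's maximal inequality. For such a group we construct an approximate identity of smoothing operators that works in all representations at once. We deduce that continuous projective unitary representations are smooth and that, in the separable case, every continuous unitary representation is a direct integral of continuous irreducible ones. No spectral condition and no quasi-invariant measure is used.

## 1. Introduction

Lie groups are modelled on Hausdorff locally convex spaces, as in [GN]. A unitary representation $\pi$ of a Lie group $G$ on $\mathcal H$ is *continuous* if its orbit maps are continuous. It is *smooth* if the vectors with smooth orbit map are dense.

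Two theorems underlie the finite-dimensional theory. Every continuous unitary representation is smooth [Gå], and, under separability assumptions, it is a direct integral of irreducible ones. Both rest on Haar measure, and both fail for the additive group of an infinite-dimensional Hilbert space ([BN], [N2, Remark 4.5]). In infinite dimensions smoothness is therefore usually imposed as an extra hypothesis; see [JN].

### Previous results

* Smoothness of all continuous unitary representations was known for nuclear spaces (by the Bochner–Minlos theorem [GV]), for Heisenberg groups of separable barrelled nuclear spaces [He], and for countable direct limits [Da] and projective limits [N1] of finite-dimensional Lie groups.
* For diffeomorphism groups, Shimomura obtained smooth vectors [S1] and irreducible decompositions [S2] under additional hypotheses, using quasi-invariant measures of Shavgulidze type.
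* Zellner [Ze] proved smoothness of *positive energy* representations of the Virasoro group, of double extensions of loop groups, and of certain oscillator groups.
* Neeb, Salmasian and Zellner [NSZ] introduced *smoothing operators*, that is, bounded operators whose range consists of smooth vectors. They constructed such operators for *semibounded* representations, which are smooth by definition, and obtained host $C^*$-algebras and direct integral decompositions for that class.

### New results

Let $\mathfrak g$ be the Lie algebra of $G$. Call $G$ *nuclear* if $\mathfrak g$ is a nuclear space. Fix a chart $\kappa$ around $1$ with convex image, $\kappa(1)=0$ and $T_1\kappa=\mathrm{id}_{\mathfrak g}$. All seminorms are continuous, and a "neighbourhood" in a group is a neighbourhood of $1$. For a seminorm $p$ on $\mathfrak g$ and $h$ in the chart domain, write
$$p[h]:=p(\kappa(h)).$$
For a probability measure $\mu$ on $G$, the *$\mu$-walk* is $g_0=1$, $g_i=h_ig_{i-1}$, where the $h_i$ are independent with law $\mu$. A measure is *symmetric* if it is invariant under inversion.

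**Definition.** $G$ is *diffusive* if for every neighbourhood $V$ there are a neighbourhood $W$ and a seminorm $p$ such that
$$\mathbb P(g_i\notin V\text{ for some }i\le n)\le n\int p[h]^2\,d\mu(h)\tag{1}$$
for all $n$ and all finitely supported symmetric probability measures $\mu$ on $W$.

For $G=\mathbb R$ this is Kolmogorov's inequality. The definition is independent of the chart, by Lemma 1 below.

Let $W^*(G)$ be the von Neumann algebra generated by $G$ in the direct sum of the GNS representations of all continuous positive definite functions. Every continuous unitary representation of $G$ extends to a normal representation of $W^*(G)$.

**Theorem A.** *Let $G$ be a diffusive nuclear Lie group. For every neighbourhood $U$ there is an element $S$ of the weakly closed convex hull of $U$ in $W^*(G)$ such that $g\mapsto gS$ is smooth for the norm topology. Consequently, every continuous unitary representation of $G$ is smooth.*

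The element $S$ replaces a test function $f\ge0$ of integral one supported in $U$. We assume neither metrizability, nor completeness, nor an exponential function.

**Theorem B.** *The following Lie groups are diffusive.*

1. *The compactly supported automorphism group $\mathrm{Aut}_c(P)$ of a finite-dimensional principal $K$-bundle $P$ over a $\sigma$-compact manifold $M$. In particular, $\mathrm{Diff}_c(M)$.*
2. *Every Lie group whose topology is initial for a family of smooth homomorphisms into diffusive groups.*
3. *Every Lie group extension, with a smooth local section, of a diffusive group by a group having an open subgroup $E/\Lambda$, where $E$ is a nuclear space and $\Lambda$ is discrete.*
4. *Every Lie group with a smooth unitary representation that is a topological embedding for the strong operator topology.*

Thus Theorem A applies to:

* $\mathrm{Diff}_c(M)$, gauge groups $\mathrm{Gau}_c(P)$, and current groups $C_c^\infty(M,K)$, including loop groups;
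* the groups of volume-preserving, symplectic and contact diffeomorphisms of a compact manifold;
* nuclear spaces;
* all covering groups and central circle extensions of these, as well as the Virasoro and affine Kac–Moody groups.

By B(4), a nuclear Lie group that embeds topologically in a unitary group satisfies Gårding's theorem **if and only if** it is diffusive. I do not know whether every regular nuclear Fréchet–Lie group is diffusive.

**Theorem C.** *Let $G$ be a separable diffusive nuclear Lie group and $\pi$ a continuous unitary representation on a separable Hilbert space. For each abelian von Neumann algebra $\mathcal Z\subseteq\pi(G)'$ there is a decomposition*
$$\pi(g)=\int^\oplus\pi_z(g)\,d\lambda(z)\qquad(g\in G)$$
*into continuous unitary representations, with diagonal algebra $\mathcal Z$. Almost all $\pi_z$ are irreducible if $\mathcal Z$ is maximal abelian in $\pi(G)'$, and factorial if $\mathcal Z$ is the centre.*

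Applied to GNS representations, this is a noncommutative Bochner–Minlos theorem: every normalized continuous positive definite function on $G$ is an average of extreme continuous ones.

**Corollary D.**

1. *Every continuous projective unitary representation of a diffusive nuclear Lie group has a dense set of rays with smooth orbit map.*
2. *If $M$ is compact, every continuous unitary representation of $\mathrm{Diff}(M)$ is a direct sum $\bigoplus_{k\ge1}\pi_k$, where $\pi_k$ extends continuously to the group of $C^k$-diffeomorphisms. A factor representation, in particular an irreducible one, extends to one of these groups.*

For connected $G$, D(1) and [JN, §4] show that every continuous projective unitary representation lifts to a smooth representation of a central Lie group extension.

Section 7 gives a $C^*$-algebra from which all continuous unitary representations arise. It also shows that a separable *full host algebra* need not exist.

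### Method

We average $\pi$ over a random walk stopped when it leaves a small neighbourhood. This is a discrete relative of Nelson's heat kernel smoothing [Nel]. An energy estimate shows that averaging gains one derivative in mean square. Nuclearity turns mean-square bounds into uniform ones, as in Minlos's theorem. Since we take weak limits of operators, no limiting measure on $G$ is needed.

## 2. Local estimates and $C^1$-vectors

**Lemma 1.** *Let $Z,E$ be locally convex spaces and $r$ a seminorm on $E$. Let $f$ be a smooth $E$-valued map near $(1,0)\in G\times Z$ with $f(1,z)=0$ for all $z$. Then $r(f(h,z))\le p[h]$ near $(1,0)$ for some seminorm $p$. If also every $f(\cdot,z)$ has zero derivative at $1$, one can arrange $r(f(h,z))\le p[h]^2$.*

*Proof.* Work in the chart, with $j=1$ or $2$ respectively. The map $(x,z,u)\mapsto\partial_u^jf(x,z)$ is continuous and homogeneous of degree $j$ in $u$. Hence $r(\partial_u^jf(x,z))\le p(u)^j$ for some $p$, all $u$, and $(x,z)$ near $0$. Apply Taylor's formula on the segment from $0$ to $x$. ∎

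For a vector-valued function $\Phi$ on $G$ put
$$\nabla_h\Phi(g)=\Phi(hg)-\Phi(g),\qquad \Delta_h\Phi(g)=\Phi(hg)+\Phi(h^{-1}g)-2\Phi(g).$$
Inversion has derivative $-\mathrm{id}$ at $1$. So if $\Phi$ is smooth near $1$, Lemma 1 gives a seminorm $p$ such that
$$r(\nabla_h\Phi(g))\le p[h],\qquad r(\Delta_h\Phi(g))\le p[h]^2\tag{2}$$
for $g,h$ near $1$. If $\Phi$ depends smoothly on a further parameter in a locally convex space, (2) holds uniformly for parameters near $0$.

For $g$ in the chart domain and $0\le s\le1$ put
$$\gamma_g(s)=\kappa^{-1}(s\kappa(g)),\qquad \xi_g(s)=\gamma_g(s)^{-1}\gamma_g'(s)\in\mathfrak g.$$
The Maurer–Cartan form and the adjoint action are jointly continuous, and linear in the vector variable. So for each seminorm $r$ on $\mathfrak g$ there are a neighbourhood $W_r$ and a seminorm $\hat r$ with
$$r(\xi_g(s))\le\hat r[g],\qquad r(\mathrm{Ad}(g^{-1})x)\le\hat r(x)\qquad(g\in W_r,\ s\in[0,1],\ x\in\mathfrak g).\tag{3}$$

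Let $\pi$ be a continuous unitary representation. For a $C^1$-vector $v$, let $x\mapsto d\pi(x)v$ be the derivative of its orbit map at $1$. The domain of $d\pi(x)$ is always the space of $C^1$-vectors. This space is $G$-invariant, $d\pi(x)$ is skew-symmetric, and $d\pi(x)\pi(g)=\pi(g)d\pi(\mathrm{Ad}(g^{-1})x)$. Integration along $\gamma_g$ gives
$$\|d\pi(x)v\|\le c\,r(x)\ \text{ for all }x\quad\Longrightarrow\quad\|\pi(g)v-v\|\le c\,\hat r[g]\ \text{ for }g\in W_r.\tag{4}$$

**Lemma 2.** *If $\|\pi(g)v-v\|\le q[g]$ near $1$ for a seminorm $q$, then $v$ is a $C^1$-vector and $\|d\pi(x)v\|\le q(x)$.*

*Proof.* Let $\alpha,\beta$ be smooth curves through $1$ at time $0$, with velocities $x,y$. Since $\beta^{-1}\alpha$ has velocity $x-y$,
$$\limsup_{t\to0}|t|^{-1}\|\pi(\alpha(t))v-\pi(\beta(t))v\|\le q(x-y).$$
So the existence and the value $\omega(x)$ of $\frac d{dt}\big|_0\pi(\alpha(t))v$ depend only on $x$. The same estimate and the Cauchy criterion show that the set $X$ where $\omega$ is defined is closed, and that $\|\omega(x)-\omega(y)\|\le q(x-y)$ on $X$.

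The curve $t\mapsto\pi(\alpha(t))v$ is Lipschitz near $0$ with values in a Hilbert space, so it is differentiable almost everywhere there. At each point of differentiability, $\alpha(t)^{-1}\alpha'(t)\in X$. Letting $t\to0$ gives $x\in X$. Thus $X=\mathfrak g$. The orbit map has directional derivative $\pi(g)\omega(x)$ in the direction $g\cdot x$, and this is jointly continuous. ∎

## 3. A domination lemma for nuclear groups

We use nuclearity in the following standard form. Every seminorm is dominated by a Hilbert seminorm. For each Hilbert seminorm $p$ there is a Hilbert seminorm $r\ge p$ with
$$\sum_jp(x_j)^2\le1\quad\text{for every $r$-orthonormal system }(x_j).\tag{5}$$

A *length function* is a map $L:G\to[0,\infty)$ with $L(1)=0$, $L(g^{-1})=L(g)$ and $L(gh)\le L(g)+L(h)$. The next lemma is a nonlinear analogue of Pietsch domination.

**Lemma 3.** *Let $G$ be nuclear, $W$ a neighbourhood in the chart domain and $p$ a seminorm. There are a neighbourhood $W'$ and a seminorm $q$ with the following property. For every finite nonempty $\Sigma\subseteq W'$ and $\delta>0$, there is a finitely supported symmetric positive measure $m$ on $W$ such that $\int p[h]^2dm(h)\le1$ and*
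$$L(g)\le(q[g]+\delta)\,\|L\|_{L^2(m)}$$
*for all $g\in\Sigma$ and all length functions $L$.*

*Proof.* Symmetrizing $m$ does not change $\|L\|_{L^2(m)}$. By Lemma 1, $p[h^{-1}]\le p_1[h]$ near $1$ for some $p_1\ge p$. After shrinking $W$ to a symmetric neighbourhood and enlarging $p$, we may therefore ignore symmetry. We may also assume that $p$ is a Hilbert seminorm. Choose $r$ as in (5), and put $W'=W_r$ and $q=\sqrt2\,\hat r$.

Fix $\Sigma$ and $\eta>0$. The set $\{\xi_g(s):g\in\Sigma,\ s\in[0,1]\}$ is compact. Hence there are an $r$-orthonormal system $x_1,\dots,x_d$ and a finite set $\Lambda\subset\mathbb Q^d$ such that each $\xi_g(s)$ is within $r$-distance $\eta$ of some
$$x(\lambda)=\sum_j\lambda_jx_j,\qquad\lambda\in\Lambda.$$
Such a $\lambda$ has Euclidean norm $|\lambda|\le\hat r[g]+\eta$. Let $b$ be a common denominator for $\Lambda$. For small $t$ put
$$u_j(t)=\kappa^{-1}(tx_j/b),\qquad e_\lambda(t)=u_1(t)^{b\lambda_1}\cdots u_d(t)^{b\lambda_d}.$$
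The smooth curve $e_\lambda$ has velocity $x(\lambda)$ at $0$.

Take $t=1/N$ with $N$ a large integer. For $g\in\Sigma$ and $0\le i<N$, choose $\lambda=\lambda(g,i)$ as above for $\xi_g(it)$, and define $\rho_{g,i}$ by
$$\gamma_g(it)^{-1}\gamma_g(it+t)=e_\lambda(t)\,\rho_{g,i}.\tag{6}$$
Apply Taylor's formula to the finitely many smooth maps $(s,t)\mapsto e_\lambda(t)^{-1}\gamma_g(s)^{-1}\gamma_g(s+t)$. It gives
$$\kappa(\rho_{g,i})=t\big(\xi_g(it)-x(\lambda)\big)+O(t^2)$$
in each seminorm, uniformly in $g$ and $i$. So for large $N$, all $u_j(t)$ and $\rho_{g,i}$ lie in $W$, and $p[\rho_{g,i}]\le2\eta t$. Put
$$m_1=\frac{b^2}{t^2}\sum_j\delta_{u_j(t)},\qquad m_2=\frac1{4\eta^2t|\Sigma|}\sum_{g,i}\delta_{\rho_{g,i}},\qquad m=\tfrac12(m_1+m_2).$$
Then $\int p[h]^2dm_1\le1$ by (5), and $\int p[h]^2dm_2\le1$. By Cauchy–Schwarz,
$$L(e_\lambda(t))\le b\sum_j|\lambda_j|L(u_j(t))\le t|\lambda|\,\|L\|_{L^2(m_1)},\qquad \sum_iL(\rho_{g,i})\le2\eta|\Sigma|^{1/2}\|L\|_{L^2(m_2)}.$$
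The product of the elements (6) over $i$ is $g$. Therefore
$$L(g)\le\sqrt2\,\big(\hat r[g]+\eta+2\eta|\Sigma|^{1/2}\big)\|L\|_{L^2(m)},$$
which suffices for small $\eta$. ∎

## 4. Proof of Theorem A

Let $G$ be diffusive and nuclear, and let $\pi$ be a continuous unitary representation. For $V\subseteq G$, let $C(V)$ be the closed convex hull of $\pi(V)$ in the weak operator topology. It is weakly compact. Separate weak continuity of multiplication gives $C(V)C(V')\subseteq C(VV')$.

Call $T\in B(\mathcal H)$ *$k$-smoothing* if, for $1\le j\le k$, the operators
$$T_j(y)=d\pi(y_1)\cdots d\pi(y_j)T,\qquad y\in\mathfrak g^j,$$
are everywhere defined and satisfy $\|T_j(y)\|\le r(y_1)\cdots r(y_j)$ for some seminorm $r$. Put $T_0=T$; every bounded operator is $0$-smoothing. The maps $T_j$ are multilinear and norm continuous, and
$$(\pi(g)T)_j(y)=\pi(g)\,T_j(\mathrm{Ad}(g^{-1})y_1,\dots,\mathrm{Ad}(g^{-1})y_j).\tag{7}$$

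**Lemma 4.** *Let $T$ be $k$-smoothing and $V$ a sufficiently small neighbourhood. If a net $A_\alpha\in\operatorname{conv}\pi(V)$ converges weakly to $A$, then $AT$ is $k$-smoothing and $(A_\alpha T)_j(y)\to(AT)_j(y)$ weakly for $j\le k$.*

*Proof.* Take $V\subseteq W_r$. By (3) and (7), $\|(A_\alpha T)_j(y)\|\le\prod_i\hat r(y_i)$ for $1\le j\le k$.

Suppose inductively that $j<k$ and that $B=(AT)_j(y)$ is defined and is the weak limit of $B_\alpha=(A_\alpha T)_j(y)$. Fix $v\in\mathcal H$. By (4), the vectors $B_\alpha v$ satisfy the hypothesis of Lemma 2 with a seminorm and a neighbourhood independent of $\alpha$. This estimate passes to the weak limit, so $Bv$ is a $C^1$-vector. For every $C^1$-vector $u$,
$$\langle d\pi(x)B_\alpha v,u\rangle=-\langle B_\alpha v,d\pi(x)u\rangle\longrightarrow\langle d\pi(x)Bv,u\rangle.$$
The net $d\pi(x)B_\alpha v$ is bounded. Its members and $d\pi(x)Bv$ lie in the closure of the space of $C^1$-vectors, because that space is invariant. Hence the net converges weakly to $d\pi(x)Bv$. The norm bounds pass to the limit. ∎

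The main step is to gain one derivative.

**Proposition 5.** *If $T$ is a $k$-smoothing contraction and $U$ is a neighbourhood, then $AT$ is $(k+1)$-smoothing for some $A\in C(U)$.*

*Proof.* **Choices.** The map
$$\Phi(g,y)=T_k(\mathrm{Ad}(g^{-1})y_1,\dots,\mathrm{Ad}(g^{-1})y_k)$$
from $G\times\mathfrak g^k$ to $B(\mathcal H)$ is norm smooth. For $k=0$ it is the constant $T$. Choose a neighbourhood $V\subseteq U$ as in Lemma 4, a zero neighbourhood $Y\subseteq\mathfrak g$ and a seminorm $p$ such that, for all $y\in Y^k$:

* $\|\Phi(g,y)\|\le1$ for $g\in V^2$;
* $\Phi(\cdot,y)$ satisfies (2) in operator norm for $g,h\in V$.

Enlarge $p$ and choose $W\subseteq V$ so that (1) holds for $V$. Take $W'$ and $q$ from Lemma 3. Fix $\Sigma$ and $\delta$, with the corresponding measure $m$.

**The stopped walk.** Choose a positive integer $n$ with $2n\ge m(G)$ and put
$$\mu=\frac m{2n}+\Big(1-\frac{m(G)}{2n}\Big)\delta_1.$$
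Let $\tau$ be the first exit time of the $\mu$-walk from $V$, and let $\sigma=\min(\tau,n)$. By (1), $\mathbb P(\tau\le n)\le\frac12$, so $\mathbb E\sigma\ge n/2$. The normalized occupation measure
$$\nu=\frac1{\mathbb E\sigma}\,\mathbb E\sum_{0\le i<\sigma}\delta_{g_i}$$
is a finitely supported probability measure on $V$. Put $A_{\Sigma,\delta}=\int\pi(g)\,d\nu(g)$.

The event $\{i<\sigma\}$ depends only on $h_1,\dots,h_i$. Telescoping therefore gives, for any real function $\Psi$ on $G$,
$$\mathbb E\Psi(g_\sigma)-\Psi(1)=\frac{\mathbb E\sigma}{2n}\iint\nabla_h\Psi(g)\,dm(h)\,d\nu(g).$$
Since $g_\sigma\in V^2$, we obtain
$$|\Psi|\le1\text{ on }V^2\quad\Longrightarrow\quad\Big|\iint\nabla_h\Psi(g)\,dm(h)\,d\nu(g)\Big|\le8.\tag{8}$$

**The energy estimate.** Fix $y\in Y^k$ and a unit vector $v$. Put $\varphi(g)=\Phi(g,y)v$ and
$$w=(A_{\Sigma,\delta}T)_k(y)v=\int\pi(g)\varphi(g)\,d\nu(g),$$
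where we used (7). Then $\|w\|\le1$. Consider the length function $L(h)=\|\pi(h)w-w\|$ and put $\mathcal E=\|L\|_{L^2(m)}$.

We apply (8) to $\Psi(g)=\operatorname{Re}\langle\pi(g)\varphi(g),w\rangle$. By unitarity,
$$\begin{aligned}\nabla_h\Psi(g)={}&\operatorname{Re}\langle\pi(g)\varphi(g),\pi(h^{-1})w-w\rangle+\operatorname{Re}\langle\pi(g)\nabla_h\varphi(g),w\rangle\\&+\operatorname{Re}\langle\pi(g)\nabla_h\varphi(g),\pi(h^{-1})w-w\rangle.\end{aligned}$$
Integrate the three terms against $m\otimes\nu$.

* The first gives $\int\operatorname{Re}\langle w,\pi(h^{-1})w-w\rangle\,dm(h)=-\frac12\mathcal E^2$.
* Symmetry of $m$ gives $\int\nabla_h\varphi(g)\,dm=\frac12\int\Delta_h\varphi(g)\,dm$. So the second has absolute value at most $\frac12\int p[h]^2dm\le\frac12$.
* The third has absolute value at most $\int p[h]L(h)\,dm\le\mathcal E$.

Thus $\frac12\mathcal E^2\le8+\frac12+\mathcal E$, and so $\mathcal E\le6$. Lemma 3 now yields
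$$\|(\pi(g)-I)(A_{\Sigma,\delta}T)_k(y)\|\le6(q[g]+\delta)\qquad(g\in\Sigma,\ y\in Y^k).$$

**The limit.** Let $A\in C(V)$ be a weak cluster point of $A_{\Sigma,\delta}$ as $\Sigma$ increases to $W'$ and $\delta\to0$. By Lemma 4, $AT$ is $k$-smoothing and
$$\|(\pi(g)-I)(AT)_k(y)\|\le6q[g]\qquad(g\in W',\ y\in Y^k).$$
By Lemma 2, $d\pi(x)(AT)_k(y)$ is everywhere defined, with norm at most $6q(x)$. Multilinearity in $y$ finishes the proof. ∎

*Proof of Theorem A.* Take for $\pi$ the defining representation of $W^*(G)$. Put $T^{(0)}=I$ and $U_0=U$. Suppose we have a neighbourhood $U_k$ and a $k$-smoothing contraction $T^{(k)}$. By Lemma 4, choose a neighbourhood $U_{k+1}$ with $U_{k+1}^2\subseteq U_k$ such that every operator in
$$\mathcal K_k=C(U_{k+1}^2)\,T^{(k)}$$
is $k$-smoothing. By Proposition 5, choose a $(k+1)$-smoothing contraction $T^{(k+1)}\in C(U_{k+1})T^{(k)}$.

The sets $\mathcal K_k$ are nonempty and weakly compact, and
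$$\mathcal K_{k+1}\subseteq C(U_{k+1})C(U_{k+1})T^{(k)}\subseteq\mathcal K_k.$$
Any $S\in\bigcap_k\mathcal K_k$ lies in $C(U)$ and is $k$-smoothing for every $k$.

Put $F_k(g,y)=\pi(g)S_k(y)$. These maps are norm continuous, by (4) and the continuity of $S_k$. If $\gamma$ is a smooth curve and $\xi=\gamma^{-1}\gamma'$, then
$$F_k(\gamma(t),y)-F_k(\gamma(0),y)=\int_0^tF_{k+1}(\gamma(s),\xi(s),y)\,ds.$$
This holds on each vector, and hence in norm, since the integrand is norm continuous. So the partial derivative of $F_k$ in $g$ is given by $F_{k+1}$. Those in the $y_i$ are given by $F_k$ itself. By induction on $n$, all $F_k$ are $C^n$. In particular $g\mapsto gS$ is norm smooth.

Now let $\rho$ be any continuous unitary representation, extended normally to $W^*(G)$. Every vector $\rho(S)v$ is smooth. Given $v$ and $\varepsilon>0$, choose $U$ with $\|\rho(g)v-v\|\le\varepsilon$ on $U$. Then $\|\rho(S)v-v\|\le\varepsilon$. ∎

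## 5. Proof of Theorem B

**Lemma 6.** *Let $1\in D\subseteq G$, let $W$ be a symmetric neighbourhood, and let $\Phi$ map $WD$ to a real vector space with a Hilbert seminorm $r$. Suppose that $\Phi(1)=0$, that $r(\Phi)\le1$ on $D$, and that (2) holds for all $g\in D$, $h\in W$. Let $\mu$ be a finitely supported symmetric probability measure on $W$, and $\tau$ the exit time of the $\mu$-walk from $D$. Then*
$$\mathbb P\big(r(\Phi(g_{\min(\tau,n)}))\ge1\big)\le2n\int p[h]^2d\mu(h).$$

*Proof.* Put $f=r(\Phi)^2$. For $g\in D$, symmetry of $\mu$ gives
$$\int\nabla_hf(g)\,d\mu=\int\Big(\langle\Phi(g),\Delta_h\Phi(g)\rangle_r+r(\nabla_h\Phi(g))^2\Big)d\mu\le2\int p[h]^2d\mu.$$
Sum over the steps before $\min(\tau,n)$ and apply Markov's inequality. ∎

The point in the applications is that (2) holds on the whole set $D$. Smoothness alone gives it only on some smaller neighbourhood.

**Proof of B(1).** Let $d=\dim P$. Choose countably many pairs of concentric closed coordinate balls $B_i\subset\operatorname{int}B_i'$ in $P$. Require that the projections of the interiors of the $B_i$ cover $M$ and that the projections of the $B_i'$ form a locally finite family. If $g$ maps each $B_i$ into its coordinate domain, put, in coordinates,
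$$R(g)=\big((g-\mathrm{id})|_{B_i}\big)_i\in\bigoplus_iC^\infty(B_i,\mathbb R^d).$$
Define $R'$ in the same way using the $B_i'$.

We use two standard properties of the Lie group structure (see [ACMM] and [KM, §§43–44]). First, $R'$ is defined and smooth near $1$. Second, the $R$-preimages of zero neighbourhoods in the locally convex direct sum form a neighbourhood basis. Both can be read off from the usual chart $X\mapsto\mathrm{Exp}\circ X$. Here $X$ is a $K$-invariant vector field supported over a compact subset of $M$, and $\mathrm{Exp}$ comes from a $K$-invariant Riemannian metric.

Let $V$ be given. Choose integers $s_i>d$ and constants $a_i\ge1$, and put
$$r(u)^2=\sum_ia_i^2\|u_i\|^2_{H^{s_i}(B_i)},\qquad D=\{g:r(R(g))<1\}.$$
By Sobolev embedding, we can take them so large that $D\subseteq V$ and $g(B_i)\subseteq B_i'$ for all $g\in D$. There are constants $C_i$ with
$$\|F\circ g\|_{H^{s_i}(B_i)}\le C_i\|F\|_{C^{s_i}(B_i')}\qquad(g\in D).\tag{9}$$
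Indeed, each term of the higher chain rule contains at most one derivative of $g$ of order greater than $s_i/2$, and that factor is bounded in $L^2$. The other derivatives of $g$ are uniformly bounded, because $s_i/2<s_i-d/2$.

For $g\in D$ and $h$ near $1$,
$$\nabla_hR(g)_i=\nabla_hR'(1)_i\circ g,\qquad\Delta_hR(g)_i=\Delta_hR'(1)_i\circ g.$$
Apply (2) to $R'$ at the point $1$, with the seminorm $\sum_ia_iC_i\|u_i\|_{C^{s_i}(B_i')}$. By (9), $R$ then satisfies (2) for all $g\in D$ and all $h$ in a fixed neighbourhood. At the exit time from $D$ we have $r(R(g_\tau))\ge1$. Lemma 6 gives (1), with the seminorm $\sqrt2\,p$.

**Proof of B(2).** A neighbourhood contains a finite intersection $\bigcap_j\beta_j^{-1}(V_j)$, where the $\beta_j$ are among the given homomorphisms. The image of a symmetric walk under $\beta_j$ is a symmetric walk. Add the inequalities (1) for the $V_j$, and use Lemma 1 to bound $p_j[\beta_j(h)]$ by $p_j'[h]$ for $h$ near $1$.

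**Proof of B(3).** Let $\beta:G\to Q$ be the quotient map and $\varsigma$ a smooth section on an open neighbourhood $Q_0$, with $\varsigma(1)=1$. Let $e:E\to\ker\beta$ be the natural homomorphism. Given $V$, choose a Hilbert seminorm $r$ on $E$ and a neighbourhood $V_Q\subseteq Q_0$ such that $e$ is injective on $\{r<2\}$ and
$$D:=\varsigma(V_Q)\,e(\{r<1\})\subseteq V.$$
Define $\Phi(\varsigma(a)e(z))=z$ for $a\in Q_0$ and $r(z)<2$. This map is smooth near $1$. Shrink $V_Q$ and choose a symmetric $W$ so that $\Phi$ is defined with $r(\Phi)<1$ on $W\varsigma(V_Q)$, and (2) holds for $g\in\varsigma(V_Q)$, $h\in W$.

We have $\Phi(ge(z))=\Phi(g)+z$ whenever $r(\Phi(g))<1$ and $r(z)<1$. Hence (2) holds for all $g\in D$. At the exit time from $D$, either $\beta(g_\tau)\notin V_Q$ or $r(\Phi(g_\tau))\ge1$. After shrinking $W$, the probability that the first happens by time $n$ is bounded by (1) for $Q$ and Lemma 1. The second is covered by Lemma 6.

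**Proof of B(4).** Given $V$, there is a smooth vector $v$ in a finite multiple $\pi$ of the given representation such that $D=\{g:\|\pi(g)v-v\|<1\}\subseteq V$. Put $\Phi(g)=\pi(g)^{-1}v-v$. The norms of $\nabla_h\Phi(g)$ and $\Delta_h\Phi(g)$ do not depend on $g$. So (2) holds for all $g$, and Lemma 6 applies. ∎

## 6. Proofs of Theorem C and Corollary D

The following argument combines Theorem A with the Hilbert–Schmidt idea behind the nuclear spectral theorem [GV].

*Proof of Theorem C.* Let $\Gamma$ be a countable dense subgroup of $G$. Then $\pi(\Gamma)'=\pi(G)'$. Disintegration theory for the separable $C^*$-algebra of the discrete group $\Gamma$ [Di, §§8.3–8.5] gives $\pi|_\Gamma=\int^\oplus\pi_z\,d\lambda(z)$, with diagonal algebra $\mathcal Z$ and with the stated irreducibility and factoriality properties. It remains to extend the $\pi_z$ to $G$.

Let $v$ be a smooth vector. By (5), there is a Hilbert seminorm $r$ such that $x\mapsto d\pi(x)v$ extends to a Hilbert–Schmidt operator on the Hilbert completion of $(\mathfrak g,r)$. Write
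$$d\pi(x)v=\sum_j\langle x,e_j\rangle_r\,w_j,\qquad\sum_j\|w_j\|^2<\infty,$$
with $(e_j)$ orthonormal. The function $c(z)=\big(\sum_j\|w_j(z)\|^2\big)^{1/2}$ is square integrable.

For a measurable set $B$, the diagonal projection $1_B$ commutes with $\pi$, and $\|d\pi(x)1_Bv\|\le r(x)\|1_Bc\|_2$. By (4),
$$\int_B\|\pi_z(g)v(z)-v(z)\|^2d\lambda\le\hat r[g]^2\int_Bc^2\,d\lambda\qquad(g\in\Gamma\cap W_r).$$
Since $B$ is arbitrary and $\Gamma$ is countable, almost every $z$ satisfies
$$\|\pi_z(g)v(z)-v(z)\|\le c(z)\,\hat r[g]\qquad\text{for all }g\in\Gamma\cap W_r.\tag{10}$$

By Theorem A, we can apply this to a dense sequence of smooth vectors $v_n$, with seminorms $r_n$ and open neighbourhoods $W_{r_n}$. For almost every $z$ the vectors $v_n(z)$ are total. For these $z$, (10) shows that $\pi_z$ is continuous for the topology that $G$ induces on $\Gamma$.

A continuous unitary representation of a dense subgroup extends uniquely to a continuous one of the whole group: if $\gamma_\alpha\to g$, the images of $\gamma_\alpha$ and of $\gamma_\alpha^{-1}$ are strongly Cauchy. After this extension, (10) holds for $v_n$ on all of $W_{r_n}$.

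Given $g\in G$, choose $\gamma_k\in\Gamma$ with $g^{-1}\gamma_k\in W_{r_n}$ and $\hat r_n[g^{-1}\gamma_k]<1/k$ for all $n\le k$. By (10), $\pi_z(\gamma_k)\to\pi_z(g)$ strongly for almost every $z$. By (4), $\pi(\gamma_k)\to\pi(g)$ strongly. Hence $z\mapsto\pi_z(g)$ is measurable, and its direct integral is $\pi(g)$ by dominated convergence. ∎

*Proof of D(1).* Conjugation defines a continuous unitary representation of $G$ on the Hilbert–Schmidt operators. Its smooth vectors are dense by Theorem A, and they are stable under adjoints. So any rank-one projection $P_0$ is a limit of selfadjoint smooth vectors $T$.

Let $Q(T)$ be the Riesz projection for the disc $|z-1|<\frac12$. The map $Q$ is holomorphic and conjugation equivariant on the open set of bounded operators with no spectrum on the boundary circle. For $T$ near $P_0$, the projection $Q(T)$ therefore has rank one, is near $P_0$, and has a norm smooth orbit map. Applying this orbit map to a suitable fixed vector gives, near any group element, a smooth nonvanishing representative of the moving ray. So the range of $Q(T)$ is a smooth ray. ∎

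*Proof of D(2).* For $k\ge1$, let $\mathcal H_k$ be the space of vectors whose orbit map is continuous for the $C^k$-topology. That topology is a group topology, so $\mathcal H_k$ is closed and invariant under both $\pi(G)$ and $\pi(G)'$. The projections onto the $\mathcal H_k$ are thus increasing and central.

By (4), each smooth vector lies in some $\mathcal H_k$. By Theorem A the projections increase to $I$, and for a factor representation one of them equals $I$. Finally, $\mathrm{Diff}(M)$ is dense in the group of $C^k$-diffeomorphisms, so the representation on $\mathcal H_k$ extends to that group. ∎

## 7. $C^*$-algebras

Let $\mathcal A$ be a $C^*$-algebra and $\eta$ a homomorphism from $G$ to the unitary group of its multiplier algebra. A nondegenerate representation $\rho$ of $\mathcal A$ extends to the multipliers, and so gives a representation $\rho_G$ of $G$.

**Corollary 7.** *For a second countable diffusive nuclear Lie group there is such a pair $(\mathcal A,\eta)$, with $\mathcal A$ separable, for which every $\rho_G$ is smooth. Every continuous unitary representation $\pi$ equals $\rho_G$ for some $\rho$ with $\rho(\mathcal A)''=\pi(G)''$.*

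*Proof.* We follow the construction in [NSZ, §4]. Apply Theorem A to a decreasing neighbourhood basis $(U_n)$, obtaining elements $S^{(n)}$. Put $b_n=S^{(n)}S^{(n)*}$, and let $\mathcal A\subseteq W^*(G)$ be the $C^*$-algebra generated by the sets $Gb_nG$. It is separable, and $G$ acts on it by multipliers. The map $g\mapsto ga$ is norm smooth for every product $a$ of generators, so every $\rho_G$ is smooth.

The element $b_n$ lies in the weakly closed convex hull of $U_nU_n^{-1}$. Hence $\pi(gb_n)\to\pi(g)$ strongly for every continuous $\pi$. Take for $\rho$ the restriction to $\mathcal A$ of the normal extension of $\pi$. ∎

The pair $(\mathcal A,\eta)$ is a *full host algebra* [Gr, NSZ] if $\rho\mapsto\rho_G$ is a bijection onto the continuous unitary representations, on every Hilbert space. Corollary 7 does not assert injectivity, and injectivity cannot be added.

**Proposition 8.** *The Heisenberg group $G=\mathbb R\times s\times s$ over the space $s$ of rapidly decreasing real sequences has no separable full host algebra.*

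*Proof.* Suppose $(\mathcal A,\eta)$ is one, and use the same letter for corresponding representations of $G$ and $\mathcal A$. By injectivity, a unitary commuting with $\rho_G$ commutes with $\rho$. So $\eta(G)$ generates $\mathcal A^{**}$, and a functional on $\mathcal A$ is determined by the values of its normal extension on $\eta(G)$.

Let $\pi_0$ be the Fock representation. For $k\in s'$ put $\pi_k(t,x,y)=e^{i\langle k,x\rangle}\pi_0(t,x,y)$, and let $\varphi_k$ be its vacuum state. For finitely supported $l$, the commutation relations give $g_l\in G$ with
$$\pi_{k+l}(a)=\pi_k\big(\eta(g_l)^*a\,\eta(g_l)\big)\qquad(k\in s',\ a\in\mathcal A).\tag{11}$$

*Step 1: limits of vacuum states.* Fix an integer $m\ge1$ and the compact box $X=\prod_n[-n^m,n^m]\subset s'$. Suppose $k^{(n)}\to k$ in $X$. Then $\varphi_{k^{(n)}}\to\varphi_k$ pointwise on $G$. Let $\psi$ be a weak-$*$ cluster point of these states in $\mathcal A^*$. It is the restriction of a cluster point $\omega$ of their extensions to the multiplier algebra, and $\omega$ dominates the canonical extension of $\psi$. On $G$, $\omega$ equals the pure positive definite function $\varphi_k$. Hence $\psi=c\varphi_k$ with $0\le c\le1$. In particular, $k\mapsto\varphi_k(b)$ is upper semicontinuous on $X$ for $b\ge0$.

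*Step 2: comparison of kernels.* Take $b\in\mathcal A$ strictly positive. By Baire's theorem, $\varphi_k(b)\ge\delta>0$ on a nonempty open subset of $X$. Put
$$k^{(n)}=(0,\dots,0,n^m,(n+1)^m,\dots).$$
For some finitely supported $l$, the open set contains $l+k^{(n)}$ for all large $n$. By (11) and Step 1, a subsequence of $\varphi_{k^{(n)}}$ converges to $c\varphi_0$ with $c>0$. By (11), all $\pi_{k^{(n)}}$ are equivalent to $\rho_m:=\pi_{k^{(1)}}$. So $\varphi_0$ vanishes on $\ker\rho_m$. Thus $\ker\rho_m\subseteq\ker\pi_0$, and $\|\rho_m(a)\|\ge\|\pi_0(a)\|$ for all $a$ and $m$.

*Step 3: the contradiction.* Choose $a$ with $\|\pi_0(a)\|=1$. The map $g\mapsto\eta(g)a$ is weakly continuous, so $F=\{g:\|\eta(g)a-a\|\le\frac12\}$ is closed. Since $\mathcal A$ is separable, countably many left translates of $F$ cover $G$. By Baire's theorem, $F^{-1}F$ is a neighbourhood, and $\|\eta(g)a-a\|\le1$ on it.

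If $m$ is large enough, this neighbourhood contains $u_n=(0,2n^{-m}e_n,0)$ for all large $n$, where $e_n$ is the $n$th unit sequence. The Fock representation is continuous for the $\ell^2$-norm, so $\rho_m(u_n)=e^{2i}\pi_0(u_n)\to e^{2i}I$ strongly. Hence $|e^{2i}-1|\,\|\rho_m(a)\|\le1$. This is impossible, since $|e^{2i}-1|>1$ and $\|\rho_m(a)\|\ge1$. ∎
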